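\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tail}{tail}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\one}{\mathbf 1}

\title[Resonances near $\Re s=\delta/2$]{An almost linear density bound for resonances near $\Re s=\delta/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

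\begin{abstract}
Consider a convex co-compact hyperbolic surface whose limit set has dimension $\delta\in(0,1)$. We prove that for $1/\log t\leq\epsilon\leq\frac12$, at most $C\epsilon(\log\frac1\epsilon)^{C}t^\delta$ resonances satisfy $|\Im s-t|\leq1$ and $\Re s\geq\frac\delta2-\epsilon$. Up to the logarithm, this is the dependence on $\epsilon$ predicted by random matrix theory. It follows that the fractal Weyl law and concentration of resonances at half the classical escape rate cannot both hold. The proof rests on a fractal uncertainty principle for the rank, which is sharp up to iterated logarithms.
\end{abstract}

\maketitle

\section{Introduction}

Let $M=\Gamma\backslash\mathbb H^2$ be a non-elementary convex co-compact hyperbolic surface of infinite area, and let $\delta\in(0,1)$ be the dimension of its limit set $\Lambda$. The nonreal resonances of $M$ are the nonreal zeroes of the entire function
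$$
Z_M(s)=\prod_{\ell}\prod_{k\geq0}\big(1-e^{-(s+k)\ell}\big),\qquad \Re s>\delta,
$$
where $\ell$ runs over the lengths of oriented primitive closed geodesics; see~\cite{Bo16}. For $t\geq10$, let $\mathcal N(\sigma,t)$ be the number of zeroes with $\Re s\geq\sigma$ and $|\Im s-t|\leq1$, counted with multiplicity. We prove

\begin{theorem}\label{t:main}
There are constants $C,\mathbf a$ depending only on $M$ such that for all $t\geq10$ and $1/\log t\leq\epsilon\leq\frac12$,
\begin{equation}\label{e:main}
\mathcal N(\tfrac\delta2-\epsilon,t)\leq C\epsilon\big(\log\tfrac1\epsilon\big)^{\mathbf a}\,t^\delta.
\end{equation}
\end{theorem}

In particular $\mathcal N(\frac\delta2,t)\leq Ct^\delta(\log\log t)^{\mathbf a}/\log t$.

The line $\Re s=\frac\delta2$ corresponds to half the classical escape rate. Jakobson--Naud~\cite{JN12} conjectured that it is the boundary of the essential spectral gap. The \emph{fractal Weyl law} is the conjecture that $\mathcal N(\sigma,t)$ has order $t^\delta$ for small enough $\sigma$. Numerical evidence has also suggested that resonances concentrate at this line~\cite{LSZ03,Bo14}. For compact surfaces, where $\delta=1$, all nonreal zeroes do lie on it. Theorem~\ref{t:main} shows that for $\delta<1$ a Weyl law excludes such concentration:

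\begin{corollary}
Assume that $\mathcal N(\sigma,t_k)\geq ct_k^\delta$ for some $\sigma\in\R$, $c>0$, and $t_k\to\infty$. Then $\mathcal N(\frac\delta2-\epsilon_k,t_k)/\mathcal N(\sigma,t_k)\to0$ for every sequence $\epsilon_k\to0$.
\end{corollary}

In the model of truncated random unitary matrices, the eigenvalue density is finite and positive at the edge of the spectrum~\cite{ZS00}. One therefore expects the first power of $\epsilon$ in~\eqref{e:main} to be optimal. We prove no lower bound on $\mathcal N$, and we settle neither the fractal Weyl law nor the Jakobson--Naud conjecture.

\subsection{A fractal uncertainty principle for the rank}

Spectral gaps follow from bounds on the norm of the Fourier transform between two fractal sets~\cite{DZa16}. The Hilbert--Schmidt norm prevents such bounds from reaching past $\Re s=\frac\delta2$. We show instead that nearly all of the Hilbert--Schmidt norm is carried by a small fraction of the singular values.

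\begin{definition}\label{d:regular}
A finite multiset $\Xi\subset[-C_0K,C_0K]$ is \emph{regular up to scale $K$ with constant $C_0$} if
$$
C_0^{-1}r^\delta\leq\#\big(\Xi\cap(\xi-r,\xi+r)\big)\leq C_0r^\delta
\quad\text{for all }\xi\in\Xi,\ 1\leq r\leq K.
$$
\end{definition}

Conjugate $\Gamma$ so that $\Lambda\subset\R$, and let $\mu$ be the Patterson--Sullivan measure, normalized as in \S\ref{s:cells}.

\begin{theorem}\label{t:rank}
Let $\Xi$ be regular up to scale $K\geq100$ with constant $C_0$. Then the operator
\begin{equation}\label{e:T}
T:\ell^2(\Xi)\to L^2(\mu),\qquad Tf(x)=\sum_{\xi\in\Xi}e^{i\xi x}f(\xi)
\end{equation}
can be written as $T'+T''$, where
\begin{equation}\label{e:rank}
\rank T'\leq CK^\delta\frac{(\log\log K)^{\mathbf b}}{\log K},\qquad
\|T''\|_{\mathrm{HS}}\leq CK^{\frac\delta2}e^{-(\log\log K)^2}.
\end{equation}
Here $\mathbf b$ depends only on $\Gamma$, and $C$ only on $\Gamma,C_0$.
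\end{theorem}

For comparison, $\#\Xi$ and $\|T\|_{\mathrm{HS}}^2$ both have order $K^\delta$. The rank bound is optimal up to the power of $\log\log K$, by Remark~\ref{r:sharp}. Regularity of $\mu$ alone does not imply~\eqref{e:rank}: for the Cantor measure of Jorgensen--Pedersen~\cite{JP98} there are regular sets $\Xi$ for which $T$ is an isometry. The nonlinearity of $\Gamma$ enters through the transfer operator estimate of Naud~\cite{Na05}.

In \S\ref{s:reduction} we deduce Theorem~\ref{t:main} from a uniform version of Theorem~\ref{t:rank}, which is proved in \S\ref{s:proof}. The idea there is as follows. Each dyadic scale contributes about equally to $\tr(T^*T)^2$. We show that over $n$ scales this second moment is produced by eigenvalues of size $n$, up to logarithms. Hence a substantial part of the Hilbert--Schmidt norm can be removed by discarding a subspace of relative dimension $1/n$. We then repeat this over successive ranges of scales.

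\subsection{Earlier work}

Guillop\'e--Lin--Zworski~\cite{GLZ04} proved that $\mathcal N(\sigma,t)\leq C_\sigma t^\delta$. The table lists the improvements of this bound that are closest to ours. The result of~\cite{Na14} holds on average over $t$, and $c>0$ denotes an unspecified constant.

\smallskip
\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l|l|l|}
\hline
Reference & Range & Bound on $\mathcal N(\sigma,t)/t^\delta$\\
\hline\hline
Naud~\cite{Na14} & $\sigma>\frac\delta2$ & $t^{-c(\sigma)}$\\
\hline
Dyatlov~\cite{Dy19} & $\sigma>\frac\delta2$ & $t^{-2(\sigma-\delta/2)+o(1)}$\\
\hline
Soares~\cite{So26} & $\sigma>\frac\delta2$ & $t^{-(2+c)(\sigma-\delta/2)+o(1)}$\\
\hline
Theorem~\ref{t:main} & $\sigma=\frac\delta2$ & $(\log t)^{-1+o(1)}$\\
\hline
Theorem~\ref{t:main} & $\sigma=\frac\delta2-\epsilon$ & $\epsilon^{1-o(1)}$\\
\hline
\end{tabular}
\end{center}
\smallskip

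None of the earlier entries gives a gain at $\sigma=\frac\delta2$. Further to the right, see also Cunningham~\cite{Cu26} and the spectral gaps of~\cite{Na05,DZa16,BD18}. Our starting point was the work of Cohen--Dyatlov~\cite{CD26}, who use nonlinearity to obtain an explicit gap for $\delta$ near $\frac12$. The survey~\cite{Zw17} gives more background.

Several ingredients below have precedents. Norms on complex $1/t$-neighborhoods of $\Lambda$ come from~\cite{GLZ04}, and stopping the transfer operator at a geometric scale comes from Dyatlov--Zworski~\cite{DZw20}. Second moments are the basis of~\cite{Na14,Dy19}. A logarithmically divergent second moment was used as an obstruction to Fourier frames by Iosevich--Lai--Liu--Wyman~\cite{ILLW22}. The fourth moment computation in \S\ref{s:heavy} is an elementary case of the martingale inequality of Junge--Xu~\cite{JX03}.

\section{Preliminaries}

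\subsection{Notation}

\begin{itemize}
\item Constants $C,c>0$ may change from line to line. They depend only on $\Gamma$ and on the constant $C_0$ in the statement at hand. Boldface exponents depend only on $\Gamma$.
\item For a finite measure $\sigma$, put $\hat\sigma(\omega)=\int e^{i\omega x}\,d\sigma(x)$.
\item The singular values of an operator $A$ are $s_j(A)$, and $\|A\|_\alpha^\alpha=\sum_j s_j(A)^\alpha$. For $0<\alpha\leq1$ this quantity is subadditive~\cite{Mc67}. By Weyl's inequality it dominates the sum of the $\alpha$-th powers of the moduli of the eigenvalues.
\item Put $\tail_\lambda(A)=\sum_j(s_j(A)-\lambda)_+^2$. This is the minimum of $\|A-A'\|_2^2$ over all $A'$ with $\|A'\|\leq\lambda$.
\end{itemize}

\subsection{Sparse measures}

\begin{definition}
A compactly supported measure $m$ on $\R$ is \emph{sparse with constant $C_0$} if unit intervals have mass at most $C_0$ and, for $1\leq r_1\leq r_2$, the part of $\supp m$ in any interval of length $r_2$ can be covered by $C_0(r_2/r_1)^\delta$ intervals of length $r_1$.
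\end{definition}

A sparse measure satisfies $m(J)\leq C|J|^\delta$ for intervals with $|J|\geq1$. The counting measure of a regular multiset is sparse. Up to a change in the constant, sparseness is preserved by the rescalings $m\mapsto\rho^\delta(\xi\mapsto\rho\xi)_*m$, uniformly in $\rho\leq1$. It is also preserved by passing to Lebesgue measure on a bounded neighborhood of $\supp m$.

For $R\geq1$, declare two points of $\supp m$ equivalent if they are joined by a chain in $\supp m$ with steps shorter than $R$. We call the equivalence classes \emph{$R$-clusters}. They are nested as $R$ varies, and distinct $R$-clusters are at distance at least $R$. A cluster of diameter $DR$ needs at least $D/3$ intervals of length $R$ to cover it. Since $\delta<1$, every $R$-cluster has diameter at most $CR$.

We call an operator on $L^2(m)$ \emph{$R$-diagonal} if it commutes with $\one_J$ for each $R$-cluster $J$, and we write $\mathcal E_R(A)=\sum_J\one_JA\one_J$.

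\subsection{Schottky groups and cells}\label{s:cells}

We use the following facts from~\cite[Chapters 14--15]{Bo16}. There are disjoint closed discs $D_a$ centered on $\R$, an involution $a\mapsto\bar a$, and generators $\gamma_a=\gamma_{\bar a}^{-1}$ of $\Gamma$ such that $\gamma_a$ maps the exterior of $D_{\bar a}$ onto the interior of $D_a$. Put $\mathbf I=\R\cap\bigcup_aD_a$.

For $p\in D_b$, let $\mathcal W(p)$ consist of the empty word and the reduced words $w=a_1\dots a_k$ with $a_k\neq\bar b$. Put $\gamma_w=\gamma_{a_1}\cdots\gamma_{a_k}$. On $D_b$, the first two derivatives of $\log\gamma_w'$ are bounded uniformly in $w$, and $|\gamma_w'|$ decays exponentially in $k$. The transfer operator
$$
\mathcal L_sf(x)=\sum_{a\neq\bar b}\gamma_a'(x)^sf(\gamma_ax),\qquad x\in D_b,
$$
is of trace class on the Bergman space of the discs, and $Z_M(s)=\det(1-\mathcal L_s)$. There are no zeroes with $\Re s>\delta$. The measure $\mu$ is the probability measure on $\Lambda$ with $\mu(\gamma E)=\int_E|\gamma'|^\delta\,d\mu$ for $\gamma\in\Gamma$. It is Ahlfors--David regular of dimension~$\delta$.

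For $p\in\mathbf I\cap D_b$, define
$$
g_p(x)=\frac1{p-x},\qquad
\mu_p=(g_p)_*\big(|g_p'|^\delta\,\mu|_{\Lambda\setminus D_b}\big).
$$
These measures are Ahlfors--David regular uniformly in $p$, and they are supported in a fixed interval $[-u_0,u_0]$. For $w\in\mathcal W(p)$, comparing poles, residues, and values at infinity gives
\begin{equation}\label{e:affine}
g_p\circ\gamma_w^{-1}=x_w+r_w\,g_{q_w},\qquad
x_w=-\frac{\gamma_w''(p)}{2\gamma_w'(p)},\quad r_w=\gamma_w'(p),\quad q_w=\gamma_wp.
\end{equation}
We call $I=x_w+r_w\supp\mu_{q_w}$ a \emph{cell} of $\mu_p$. It has \emph{center} $x_I=x_w$, \emph{ratio} $r_I=r_w$, and \emph{type} $q_I=q_w$. By~\eqref{e:affine},
\begin{equation}\label{e:cell}
\int_If\,d\mu_p=r_I^\delta\int f(x_I+r_Iu)\,d\mu_{q_I}(u).
\end{equation}
The cell of $w$ is the disjoint union of its \emph{children}, the cells of the words $aw\in\mathcal W(p)$. These are at mutual distance at least $cr_w$.

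For $0<\rho<1$, let $\mathcal Z_p(\rho)$ be the set of words, or cells, which have ratio at most $\rho$ while all their proper suffixes have ratio greater than $\rho$. These cells partition $\supp\mu_p$, have ratios $\asymp\rho$, and are at mutual distance at least $c\rho$. Also, each point lies in boundedly many cells with ratio in a given dyadic range.

Finally, $\gamma_a^{-1}$ is an affine function of $g_{\gamma_a\infty}$. So each $\Lambda\cap D_{\bar a}$ satisfies~\eqref{e:cell} for the measure $\mu$, with type $\gamma_a\infty$. Thus $\mu$ also decomposes into cells at every scale.

\begin{lemma}\label{l:mean}
There is $B\geq2$ such that $\int_1^B|\hat\mu_p(\theta\omega)|^2\,d\theta\geq c|\omega|^{-\delta}$ for all $p\in\mathbf I$ and $|\omega|\geq1$.
\end{lemma}

\begin{proof}
For $R\geq1$, regularity gives
$$
\int e^{-\xi^2/R^2}|\hat\mu_p(\xi)|^2\,d\xi
=\sqrt\pi R\iint e^{-R^2(x-x')^2/4}\,d\mu_p\,d\mu_p\asymp R^{1-\delta}.
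$$
In particular $\int_{-R}^R|\hat\mu_p|^2\leq CR^{1-\delta}$ for all $R\geq1$. Take $R=\sqrt B|\omega|$. Since $\delta<1$, the regions $|\xi|\leq|\omega|$ and $|\xi|\geq B|\omega|$ contribute at most half of the first integral when $B$ is large.
\end{proof}

Fix this $B$ and write $\E f=\int_1^Bf(\theta)\,d\theta$. Fix also $\chi\in C_{\mathrm c}^\infty((\frac12,2B);[0,1])$ equal to $1$ on $[1,B]$. Expanding the square shows that for every finite positive measure $\sigma$,
\begin{equation}\label{e:mean-upper}
\int\chi(\theta)|\hat\sigma(\theta\omega)|^2\,d\theta\leq C\sigma(\R)\sup_{|J|=1/|\omega|}\sigma(J).
\end{equation}
For a measure $m$, define
$$
T_m=T_m(\theta):L^2(m)\to L^2(\sigma),\qquad T_mf(x)=\int e^{i\theta\xi x}f(\xi)\,dm(\xi).
$$
The kernel of $T_m^*T_m$ is $\hat\sigma(\theta(\xi'-\xi))$. Suppose that $\sigma(J)\leq C\min(1,|J|^\delta)$ for all intervals $J$, and that $m$ is sparse and supported in an interval of length $CL$, where $L\geq2$. Then~\eqref{e:mean-upper} gives
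\begin{equation}\label{e:S4}
\E\|T_m\|_4^4\leq C\iint(1+|\xi-\xi'|)^{-\delta}\,dm\,dm\leq CL^\delta\log L.
\end{equation}
We write $T_J$ for the restriction of $T_m$ to functions supported in $J$.

\begin{remark}\label{r:sharp}
By~\eqref{e:S4}, any $\Xi$ as in Theorem~\ref{t:rank} has a dilate $\theta\Xi$, with $1\leq\theta\leq B$, for which $\|T\|_4^4\leq CK^\delta\log K$. Suppose that $\|T-T'\|_2^2\leq\frac12\|T\|_2^2$ and $\rank T'=k$. Then $cK^\delta\leq\sum_{j\leq k}s_j(T)^2\leq k^{1/2}\|T\|_4^2$, so $k\geq cK^\delta/\log K$.
\end{remark}

\subsection{Equidistribution of cells}

We use the following known result. Its high frequency part is~\cite[Theorem 2.3]{Na05}. The rest is Ruelle--Perron--Frobenius theory for a non-lattice roof function; see~\cite{Na05,PP90}.

\begin{theorem}\label{t:Naud}
There is $\kappa\in(0,\delta)$ such that $(1-\mathcal L_s)^{-1}$, acting on $C^1(\mathbf I)$, is meromorphic near $\{|\Re s-\delta|\leq\kappa\}$. Its only pole there is $s=\delta$. This pole is simple, with residue $f\mapsto H\int f\,d\mu$ for a positive function $H\in C^1(\mathbf I)$. In this strip the norm is $O(|\Im s|^2)$ for $|\Im s|\geq1$.
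\end{theorem}

\begin{lemma}\label{l:equi}
Let $\Psi\in C^\infty(\R_r\times\mathbf I_q)$ vanish for $r\leq-C_0$, and assume that its derivatives of order at most $5$ are bounded by $\|\Psi\|e^{-2\delta r}$. Then for $p\in\mathbf I$ and $0<\rho\leq1$,
$$
\rho^\delta\sum_{w\in\mathcal W(p)}\Psi\Big(\log\frac\rho{r_w},q_w\Big)
=H(p)\iint e^{\delta r}\Psi(r,q)\,dr\,d\mu(q)+O(\rho^\kappa\|\Psi\|).
$$
\end{lemma}

\begin{proof}
Put $\Psi_s(q)=\int e^{sr}\Psi(r,q)\,dr$. In the strip of Theorem~\ref{t:Naud} we have $\|\Psi_s\|_{C^1}\leq C(1+|s|)^{-4}\|\Psi\|$. By Fourier inversion, the left-hand side equals
$$
\frac1{2\pi i}\int_{\Re s=\delta+\kappa}\rho^{\delta-s}\,(1-\mathcal L_s)^{-1}\Psi_s(p)\,ds.
$$
Move the contour to $\Re s=\delta-\kappa$.
\end{proof}

The next estimate controls the mean square of $\hat\mu_p$ over short intervals.

\begin{lemma}\label{l:short}
Fix $f_0\in C_{\mathrm c}^\infty((-2,2))$. For $p\in\mathbf I$, $0<\rho\leq1$, and $|\omega|\geq1$,
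$$
\bigg|\iint f_0\Big(\frac{x-x'}\rho\Big)e^{i\omega(x-x')/\rho}\,d\mu_p(x)\,d\mu_p(x')\bigg|
\leq C_{f_0}\rho^\delta\big(|\omega|^{-\delta}+\rho^\kappa|\omega|^5\big).
$$
\end{lemma}

\begin{proof}
Put $f(y)=f_0(y)e^{i\omega y}$, and sort the pairs $(x,x')$ by the smallest cell containing both points. By~\eqref{e:cell}, the integral is $\rho^{2\delta}\sum_w\Psi(\log(\rho/r_w),q_w)$, where
$$
\Psi(r,q)=e^{-2\delta r}\iint f\big(e^{-r}(u-u')\big)\,d\mu_q(u)\,d\mu_q(u')
$$
and $u,u'$ are restricted to distinct children of $\supp\mu_q$. Here $|u-u'|\asymp1$, so $\Psi$ vanishes for $r\leq-C$. Pulling the integral back by $g_q$ shows that $\Psi$ is smooth, with $\|\Psi\|\leq C|\omega|^5$. Now apply Lemma~\ref{l:equi} and note that for $|v|\asymp1$,
\[
\int e^{-\delta r}f(e^{-r}v)\,dr=|v|^{-\delta}\int_0^\infty f(\pm y)y^{\delta-1}\,dy=O(|\omega|^{-\delta}).\qedhere
\]
\end{proof}

\section{Reduction to a rank bound}\label{s:reduction}

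The following statement is proved in \S\ref{s:proof}.

\begin{proposition}\label{p:rank}
Theorem~\ref{t:rank} holds with $\mu$ replaced by $\mu_p$, uniformly in $p\in\mathbf I$.
\end{proposition}

It implies Theorem~\ref{t:rank}, because $\mu$ is a finite union of cells. In this section we show that it also implies Theorem~\ref{t:main}. By~\cite{GLZ04} we may assume that $\epsilon$ is small, and hence that $t$ is large. Put
$$
h=\frac1t,\qquad s_0=\frac\delta2+it,\qquad \tau=\frac1{4\epsilon}\leq\frac14\log t,\qquad\alpha=\frac1{\log\tau}.
$$

\subsection{The space of resonant states}

Consider functions $F(x,r)$, holomorphic for $x$ in the open discs and entire in $r$, which satisfy
\begin{equation}\label{e:renewal}
F(x,r)=\sum_{a\neq\bar b}\gamma_a'(x)^{s_0}F\big(\gamma_ax,r+\log\gamma_a'(x)\big),\qquad x\in D_b^\circ.
\end{equation}

\begin{lemma}\label{l:states}
There is a space $\mathcal V$ of solutions to~\eqref{e:renewal}, invariant under $\partial_r$, such that $\dim\mathcal V=\mathcal N(\frac\delta2-\epsilon,t)$. All eigenvalues $z$ of $\partial_r$ on $\mathcal V$ satisfy $-\epsilon\leq\Re z\leq\frac12$ and $|\Im z|\leq1$.
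\end{lemma}

\begin{proof}
Let $s_0+z$ be one of the zeroes being counted. By Gohberg--Sigal theory~\cite{GS71}, for $\zeta$ near $z$ we have
$$
1-\mathcal L_{s_0+\zeta}=U_1(\zeta)\Big(P_0+\sum_{i\geq1}(\zeta-z)^{k_i}P_i\Big)U_2(\zeta).
$$
Here $U_1,U_2$ are holomorphic and invertible, the $P_i$ are complementary projections, $P_i$ has range $\mathbb Cv_i$ for $i\geq1$, and $\sum k_i$ is the multiplicity of the zero. The functions
$$
F_{il}=\operatorname{Res}_{\zeta=z}\ e^{\zeta r}(\zeta-z)^{-l}U_2(\zeta)^{-1}v_i,\qquad 1\leq l\leq k_i,
$$
solve~\eqref{e:renewal}. They satisfy $(\partial_r-z)F_{il}=F_{i,l-1}$ with $F_{i0}=0$. The $F_{i1}$ are linearly independent, hence so are all the $F_{il}$. Let $\mathcal V$ be their span over all the zeroes.
\end{proof}

We give $\mathcal V$ the Hilbert norm
\begin{equation}\label{e:norm}
\|F\|^2=\int_\R\int_{|\zeta|=1}\int_\Lambda|F(x+h\zeta,r)|^2e^{-8|r|}\,d\mu(x)\,|d\zeta|\,dr.
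\end{equation}
For $y\in\Lambda$, let $|F|_y^2$ be $h^{-\delta}$ times the part of this integral where $|x-y|\leq h/4$. Then $\int|F|_y^2\,d\mu(y)\leq C\|F\|^2$. Define
$$
\widetilde F(x,r)=\pi^{-\frac12}\int_\R e^{-(r-r')^2}F(x,r')\,dr',\qquad
\mathcal KF(x,r)=\widetilde F(x,r+\tau).
$$
On $\mathcal V$ we have $\mathcal K=\exp(\tau\partial_r+\frac14\partial_r^2)$. So $\mathcal K$ preserves $\mathcal V$, and its eigenvalues have modulus at least $e^{-1/2}$.

By Cauchy's formula, for complex $y'$ and $r$,
\begin{equation}\label{e:pointwise}
|\widetilde F(y',r)|\leq C|F|_y\qquad\text{if }|y'-y|\leq h/4\text{ and }r=O(1).
\end{equation}
Let $j\in\mathbb Z$ be such that $K:=e^{\tau+j}>1$. Let $x$ lie in the same disc as $p\in\Lambda$. Iterating~\eqref{e:renewal} for $\widetilde F$ gives
\begin{equation}\label{e:iterated}
\mathcal KF(x,j+r)=\sum_{w\in\mathcal Z_p(1/K)}\gamma_w'(x)^{s_0}\,
\widetilde F\big(\gamma_wx,\,r+\log(K\gamma_w'(x))\big),
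\end{equation}
and here $\log(K\gamma_w'(x))=O(1)$.

\subsection{Counting the resonances}

\begin{proof}[Proof of Theorem~\ref{t:main}]
View $\mathcal K$ as a map from $\mathcal V$ into the $L^2$ space in~\eqref{e:norm}. Write $\mathcal K=\mathcal K'+\mathcal K''$, where $\mathcal K'$ is the restriction of the output to the intervals $r\in[j,j+1]$ with $|j|\leq\tau/2$.

\noindent 1. We first show that
\begin{equation}\label{e:small}
\|\mathcal K''\|\leq Ce^{-\tau/2}.
\end{equation}
The map $F\mapsto\widetilde F$ is bounded by Young's inequality. For $r\leq-\tau+C$ we have $e^{-4|r|}\leq Ce^{-4\tau}e^{-4|r+\tau|}$, so this region contributes $O(e^{-4\tau})$.

For the remaining $j$, the number $K=e^{\tau+j}$ exceeds a large constant. Evaluate~\eqref{e:iterated} at $x+h\zeta$, with $x\in\Lambda$ and with one $p$ chosen in each disc. There are $O(K^\delta)$ terms, and by~\eqref{e:pointwise} each is $O(K^{-\delta/2}|F|_{\gamma_wx})$. The image under $\gamma_w$ of the part of $\mu$ in that disc is at most $CK^\delta\mu$. Hence the interval $[j,j+1]$ contributes at most $CKe^{-4|j|}$ to the operator norm. For $|j|>\tau/2$ this is at most $Ce^{-|j|}$, which gives~\eqref{e:small}.

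\noindent 2. Now let $|j|\leq\tau/2$, so that $\log K\asymp\tau$ and $hK^2\leq1$. Partition $\Lambda$ into $O((hK)^{-\delta})$ cells $I$ of ratio $r_I\asymp c_0hK$, where $c_0$ is a small constant. Fix $I$ and a point $p\in I$. Consider
$$
x=x_I+r_Iu+h\zeta,\qquad |u|\leq2u_0,\quad|\zeta|\leq2,\quad |r|\leq2,
$$
with $u,\zeta,r$ complex. For $w\in\mathcal Z_p(1/K)$ we have $|\gamma_wx-\gamma_wp|\leq h/4$. By Taylor's formula and~\eqref{e:affine},
$$
t\log\gamma_w'(x)=(\text{real constant})+\xi_wu+O(1),\qquad\xi_w:=-2tr_Ix_w.
$$
Thus~\eqref{e:iterated} takes the form
$$
r_I^{\delta/2}\,\mathcal KF(x,j+r)=\sum_we^{i\xi_wu}\,\Phi_w(u,\zeta,r)F,
$$
where the linear functionals $\Phi_w$ are holomorphic in $(u,\zeta,r)$ and satisfy $|\Phi_wF|\leq Ch^{\delta/2}|F|_{\gamma_wp}$.

If neither of two words $w,w'$ is a prefix of the other, then $|\gamma_wp-\gamma_{w'}p|\geq c/K>h$. Otherwise their lengths differ by $O(1)$, because their ratios are comparable. So the $h/4$-neighborhoods of the points $\gamma_wp$ have bounded overlap. It follows that $\Phi=(\Phi_w):\mathcal V\to\ell^2$ is bounded uniformly on the polydisc.

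\noindent 3. The points $x_w$ are the centers of the cells in $\mathcal Z_p(1/K)$, and $tr_I\asymp K$. Since $\mu_p$ is Ahlfors--David regular, the multiset $\Xi=\{\xi_w\}$ is regular up to scale $K$ with a constant depending only on $\Gamma$. Let $T:\ell^2(\Xi)\to L^2(\mu_{q_I})$ be the operator~\eqref{e:T}.

We apply the inequality $\|A\|_\alpha^\alpha\leq(\rank A)^{1-\alpha/2}\|A\|_2^\alpha$ to both summands in Proposition~\ref{p:rank}. Since $\|T'\|_2^2$ and $\rank T''$ are $O(K^\delta)$, and $\log\log K=\log\tau+O(1)$, we get
$$
\|T\|_\alpha^\alpha\leq CK^\delta(\log\tau)^{\mathbf b}/\tau.
$$
Expand $\Phi$ in the monomials $(u/u_0)^{k_1}\zeta^{k_2}r^{k_3}$. These are bounded by $1$ on the domain of integration, and their coefficients have norm at most $C2^{-k_1-k_2-k_3}$. So the part of $\mathcal K'$ belonging to $(j,I)$ has $\|\cdot\|_\alpha^\alpha$ at most $C\alpha^{-3}e^{-4\alpha|j|}\|T\|_\alpha^\alpha$. Summing over $I$ and $j$,
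$$
\|\mathcal K'\|_\alpha^\alpha\leq Ct^\delta(\log\tau)^{\mathbf b+4}/\tau.
$$

\noindent 4. Let $d=\dim\mathcal V$. By Weyl's inequality and~\eqref{e:small},
$$
e^{-\alpha/2}d\leq\|\mathcal K\|_\alpha^\alpha\leq\|\mathcal K'\|_\alpha^\alpha+Ce^{-\alpha\tau/2}d.
$$
The last term can be absorbed when $\tau$ is large. This proves~\eqref{e:main} with $\mathbf a=\mathbf b+4$.
\end{proof}

\section{Proof of the rank bound}\label{s:proof}

It remains to prove Proposition~\ref{p:rank}. The estimates of \S\S\ref{s:blocks}--\ref{s:heavy} hold on average over a dilation parameter $\theta$. In \S\ref{s:end} the ratios of the cells of $\mu_p$ supply this average.

\subsection{Interaction of two frequency bands}\label{s:blocks}

\begin{definition}
A \emph{block of size $L$ with constant $C_0$} is a family of operators
$$
Y(\theta)=T_m^*\,\phi\,T_{m'}:L^2(m')\to L^2(m)
$$
with the following properties:
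\begin{itemize}
\item $T_m$ and $T_{m'}$ map into $L^2(\mu_p)$ for some $p\in\mathbf I$;
\item $m,m'$ are sparse with constant $C_0$, and their supports lie in $[-C_0L,C_0L]$ at distance at least $L/C_0$ from each other;
\item $\phi$ is a function on $\supp\mu_p$ whose supremum norm and Lipschitz constant are at most $C_0$.
\end{itemize}
\end{definition}

The adjoint of a block is a block, and trivially $\|Y\|\leq CL^\delta$. We will show that most of $\|Y\|_2$ comes from singular values not much larger than $\log L$. In this subsection $L$ is large, and
\begin{equation}\label{e:params}
n=\log L,\quad N_1=n^{4/\delta},\quad N=N_1^{5+6/\kappa},\quad R=L/N_1,\quad\rho=N/L.
\end{equation}
Fix an even function $\psi\in C_{\mathrm c}^\infty((-1,1))$ with $\psi\geq0$ and $\int\psi=1$. We take its support small enough, depending on $C_0$, that $\hat\psi\geq\frac12$ at the bounded arguments which occur below.

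\subsubsection{Distinct cells}

Let $A^{\mathrm{far}}$ be the operator on $L^2(\mu_p)$ with kernel
$$
\phi(x)\,\widehat{m'}(\theta(x-x'))\,\overline{\phi(x')}
$$
when $x,x'$ lie in distinct cells of $\mathcal Z_p(\rho)$, and with kernel $0$ otherwise.

\begin{lemma}\label{l:far}
For each $R$-cluster $J$ of $m$ we have $\E\|T_J^*A^{\mathrm{far}}T_J\|_1\leq CR^\delta/n$.
\end{lemma}

\begin{proof}
1. Translating $m$ and $m'$ together, we may assume that $0\in J$. Then $|\xi|\leq CR$ on $J$ and $|\xi|\asymp L$ on $\supp m'$. Let $\sigma$ be $R^{1-\delta}$ times Lebesgue measure on the $1/R$-neighborhood of $\supp\mu_p$. The identity
$$
e^{i\theta\xi x}=\hat\psi(\theta\xi/R)^{-1}\int R^\delta\psi(R(x-z))e^{i\theta\xi z}\,d\sigma(z),\qquad x\in\supp\mu_p,
$$
factors $T_J$ through the corresponding operator $\widetilde T_J$ with values in $L^2(\sigma)$. By H\"older's inequality,
$$
\|T_J^*A^{\mathrm{far}}T_J\|_1\leq4\|\widetilde T_J\|_4^2\,\|\mathcal C\|_{L^2(\sigma\times\sigma)}.
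$$
Here $\mathcal C(z,z')$ is the integral of the kernel of $A^{\mathrm{far}}$ against $\nu_z\times\nu_{z'}$, and
$$
d\nu_z(x)=R^\delta\psi(R(x-z))\,d\mu_p(x),\qquad\nu_z(\R)\leq C.
$$
By~\eqref{e:S4}, $\E\|\widetilde T_J\|_4^4\leq CnR^\delta$. Since $N_1^\delta=n^4$, it suffices to prove
\begin{equation}\label{e:far-goal}
\E\|\mathcal C\|_{L^2(\sigma\times\sigma)}^2\leq CnN_1^{-\delta}R^\delta.
\end{equation}

Each $\nu_z$ is supported in a single cell of $\mathcal Z_p(\rho)$. Thus either $\mathcal C(z,z')=0$, or $|z-z'|\geq c\rho$ and
\begin{equation}\label{e:C}
\mathcal C(z,z')=\iiint e^{i\theta\xi(x-x')}\phi(x)\overline{\phi(x')}\,d\nu_z(x)\,d\nu_{z'}(x')\,dm'(\xi).
\end{equation}
We consider the region $d\leq|z-z'|<2d$ for each of the $O(n)$ dyadic numbers $d\in[c\rho,C]$.

\noindent 2. Divide $\R$ into intervals $\Delta$ of length $N_1^2/d$. This length lies between $1$ and $CN_1^{-2}R$. Let $m'_\Delta$ be the restriction of $m'$ to $\Delta$, and let $\mathcal C_\Delta$ be the corresponding part of~\eqref{e:C}. The phase in $\mathcal C_\Delta\overline{\mathcal C_{\tilde\Delta}}$ is $\theta$ times $(\xi-\tilde\xi)(z-z')+O(N_1)$. If $\Delta,\tilde\Delta$ are $k\geq2$ steps apart, this factor has size at least $kN_1^2/4$. The decay of $\hat\chi$ gives
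\begin{equation}\label{e:decouple}
\int\chi|\mathcal C|^2\,d\theta\leq3\sum_\Delta\int\chi|\mathcal C_\Delta|^2\,d\theta+CN_1^{-4}\sum_\Delta m'(\Delta)^2.
\end{equation}

Next divide $\R$ into intervals $U$ of length $s=dN_1^{-4}$. For each pair $U,U'$ meeting our region, fix $v\in U-U'$, so that $|v|\asymp d$. Fix also $\xi_\Delta\in\supp m'_\Delta$. For $z\in U$ and $z'\in U'$ we have
\begin{equation}\label{e:freeze}
|\mathcal C_\Delta(z,z')|\leq C\big|\hat\nu_z(\theta\xi_\Delta)\,\hat\nu_{z'}(\theta\xi_\Delta)\,\widehat{m'_\Delta}(\theta v)\big|+CN_1^{-2}m'(\Delta).
\end{equation}
Indeed, $\phi$ varies by $O(1/R)$ on $\supp\nu_z$, and $(\xi-\xi_\Delta)(x-z)=O(N_1^{-2})$ there. Moreover $|\widehat{m'_\Delta}|$ has Lipschitz constant at most $|\Delta|\,m'(\Delta)$, and $|\Delta|s=N_1^{-2}$.

\noindent 3. We claim that
\begin{equation}\label{e:local}
\int_U|\hat\nu_z(\omega)|^2\,d\sigma(z)\leq CN_1^{-\delta}s^\delta\qquad\text{for }|\omega|\asymp L.
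\end{equation}
We have $Rs\geq cN_1^{6/\kappa}$, so boundedly many cells $I\in\mathcal Z_p(s)$ meet the $1/R$-neighborhood of $U$. Restrict $\mu_p$ to one of these cells and extend the integral in $z$ to all of $\R$. The result is
$$
R^\delta\iint_{I\times I}(\psi*\psi)(R(x-x'))e^{i\omega(x-x')}\,d\mu_p\,d\mu_p.
$$
By~\eqref{e:cell} and Lemma~\ref{l:short} at scale $1/(Rr_I)$, this is at most
$$
Cr_I^\delta\big(N_1^{-\delta}+(Rs)^{-\kappa}N_1^5\big),
$$
which gives~\eqref{e:local}.

\noindent 4. Insert~\eqref{e:freeze} into~\eqref{e:decouple}. Integrate first over $U\times U'$, using~\eqref{e:local}, and then in $\theta$, using~\eqref{e:mean-upper}. Since $\sum_\Delta m'(\Delta)^2\leq CL^\delta N_1^{2\delta}d^{-\delta}$, each pair $U,U'$ contributes at most
$$
Cs^{2\delta}\big(N_1^{-2\delta}+N_1^{2\delta-4}\big)L^\delta d^{-\delta}
\leq Cs^{2\delta}d^{-\delta}N_1^{-\delta}R^\delta.
$$
There are $O(d^\delta s^{-2\delta})$ pairs meeting $\supp(\sigma\times\sigma)$ in our region. Summing over them and over $d$ proves~\eqref{e:far-goal}.
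\end{proof}

\subsubsection{Reduction of the size}

We now bound a block of size $L$ in terms of blocks of the much smaller size $N$.

\begin{lemma}\label{l:recursion}
For each $C_0$ there is $C_1$ with the following property. Let $0<\eta\leq1\leq\lambda_1$, and let $L$ be large depending on $C_0,\eta$. Assume that all blocks $X$ of size $N$ with constant $C_1$ satisfy $\E\tail_{\lambda_1}(X)\leq\eta N^\delta$. Let $Y$ be a block of size $L$ with constant $C_0$, and let $\lambda\geq Bn\lambda_1^4/\eta$. Then
\begin{equation}\label{e:recursion}
\E\tail_\lambda(Y)\leq C\eta L^\delta,\qquad\E\|Q_\lambda Y\|_2^2\leq C\eta L^\delta,
\end{equation}
where $Q_\lambda$ is the spectral projection of $\mathcal E_R(YY^*)$ onto $(\lambda,\infty)$. The constant $C$ does not depend on $\eta$ or $\lambda_1$.
\end{lemma}

\begin{proof}
1. Write $Y=\sum_IY_I$, where $Y_I=T_m^*\one_I\phi T_{m'}$ and $I\in\mathcal Z_p(\rho)$. Let $\theta_0\in[1,B]$ and $|\theta-\theta_0|\leq2/N$. Let $\tilde m$ be Lebesgue measure on the $(1+2C_0)$-neighborhood of $\rho\supp m$. Define $S_I:L^2(m)\to L^2(\tilde m)$ by
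$$
S_If(\zeta)=\rho^{\delta/2}\int\theta_0\,\psi(\theta_0\zeta-\theta\rho\xi)\,e^{i\theta\xi x_I}f(\xi)\,dm(\xi).
$$
Schur's test gives $\|S_I\|\leq C$. For $x=x_I+\rho v\in I$ we have
$$
\rho^{\delta/2}\,T_mf(x)=\hat\psi(v)^{-1}\int e^{i\theta_0\zeta v}S_If(\zeta)\,d\tilde m(\zeta).
$$
Define $S_I'$ in the same way from $m'$. By~\eqref{e:cell},
$$
Y_I(\theta)=S_I^*X_I(\theta_0)S_I',
$$
where, with $\beta=r_I/\rho\asymp1$, the operator $X_I(\theta_0)$ has kernel
$$
\beta^\delta\int e^{i\theta_0\beta(\zeta'-\zeta)u}\,\phi(x_I+r_Iu)\,\hat\psi(\beta u)^{-2}\,d\mu_{q_I}(u).
$$
After dilating $\zeta,\zeta'$ by $\beta$, this is a block of size $N$ with a constant $C_1$ depending only on $C_0$. Split it as $X_I'+X_I''$, with $\|X_I'\|\leq\lambda_1$ and $\|X_I''\|_2^2=\tail_{\lambda_1}(X_I)$. Both parts depend on $\theta_0$ but not on $\theta$.

Let $\E'$ denote $N$ times the integral over the pairs $\theta,\theta_0\in[1,B]$ with $|\theta-\theta_0|\leq1/N$. On nonnegative functions of only one of these variables, $\E\leq\E'\leq2\E$. There are $O(\rho^{-\delta})$ cells, so
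\begin{equation}\label{e:X''}
\E'\sum_I\|X_I''\|_2^2\leq C\eta L^\delta.
\end{equation}

\noindent 2. We record two estimates. First, the operator $\Sigma=\theta_0^{-1}\sum_IS_I^*S_I$ has kernel
$$
(\psi*\psi)(\theta\rho(\xi-\xi'))\ \rho^\delta\sum_Ie^{i\theta(\xi'-\xi)x_I}.
$$
It is independent of $\theta_0$, and it is $R$-diagonal since $2/\rho<R$. Applying~\eqref{e:mean-upper} to the measure with mass $\rho^\delta$ at each $x_I$, we get as in~\eqref{e:S4}
\begin{equation}\label{e:Sigma}
\E\|\Sigma\|_2^2\leq CnL^\delta.
\end{equation}
Second, we have
\begin{equation}\label{e:sandwich}
\E'\Big\|\sum_IS_I^*X_I''S_I'\Big\|_2^2\leq C\eta L^\delta.
\end{equation}
To see this, fix $\theta_0$. The $I$-th summand has kernel $e^{i\theta(\xi'-\xi)x_I}F_I(\theta,\xi,\xi')$. Since $\rho|\xi|,\rho|\xi'|\leq CN$, Schur's test gives
$$
\|(N^{-1}\partial_\theta)^kF_I\|_{L^2(m\times m')}\leq C\|X_I''\|_2,\qquad k\leq2.
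$$
Insert a smooth cutoff in $N(\theta-\theta_0)$, expand the square, and integrate by parts twice in $\theta$. As $|\xi-\xi'|\geq L/C_0$, the pair $I,I'$ contributes at most
$$
C(1+|x_I-x_{I'}|/\rho)^{-2}\,\|X_I''\|_2\,\|X_{I'}''\|_2.
$$
An interval of length $\rho$ contains boundedly many centers, so~\eqref{e:sandwich} follows from~\eqref{e:X''}.

\noindent 3. Let $Q=Q(\theta)$ be any measurable family of $R$-diagonal orthogonal projections. Then
$$
\|QY\|_2^2=\sum_I\|QY_I\|_2^2+\sum_J\tr\big(Q\,T_J^*A^{\mathrm{far}}T_J\big),
$$
where $J$ runs over the $O(N_1^\delta)$ many $R$-clusters of $m$. We have
$$
\|QY_I\|_2\leq C\lambda_1\|S_IQ\|_2+C\|X_I''\|_2,\qquad
\sum_I\|S_IQ\|_2^2\leq B(\rank Q)^{\frac12}\|\Sigma\|_2.
$$
We may assume that $1/n\leq\eta$. Then Lemma~\ref{l:far}, \eqref{e:X''}, and~\eqref{e:Sigma} give
\begin{equation}\label{e:Q}
\E\|QY\|_2^2\leq C\eta L^\delta+C\lambda_1^2\big(nL^\delta\,\E\rank Q\big)^{\frac12}.
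\end{equation}
For $Q=Q_\lambda$ we have $\lambda\rank Q\leq\|QY\|_2^2$. Inserting this in~\eqref{e:Q} proves the second bound in~\eqref{e:recursion}.

\noindent 4. Now let $Q$ be the spectral projection of $\Sigma$ onto $(\lambda_0,\infty)$, where $\lambda_0=n\lambda_1^2/\eta$. By~\eqref{e:Sigma}, $\E\rank Q\leq CnL^\delta/\lambda_0^2$. So~\eqref{e:Q} gives $\E\|QY\|_2^2\leq C\eta L^\delta$. Define $Q'$ similarly from $m'$. The same argument for $Y^*$ gives $\E\|YQ'\|_2^2\leq C\eta L^\delta$. With $P=1-Q$ and $P'=1-Q'$,
$$
Y=P\Big(\sum_IS_I^*X_I'S_I'\Big)P'+P\Big(\sum_IS_I^*X_I''S_I'\Big)P'+QY+PYQ'.
$$
Since $\sum_I\|S_IPf\|^2\leq B\lambda_0\|f\|^2$, and likewise for $S_I'P'$, the first term has norm at most $B\lambda_0\lambda_1\leq\lambda$. For each of the other three terms, $\E'\|\cdot\|_2^2\leq C\eta L^\delta$. This proves the first bound in~\eqref{e:recursion}.
\end{proof}

\begin{corollary}\label{c:block}
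There is $\mathbf b_1$ such that the following holds for every $\eta>0$ and all $L$ large depending on $C_0,\eta$. If $Y$ is a block of size $L$ with constant $C_0$ and $\lambda\geq\log L\,(\log\log L)^{\mathbf b_1}$, then
$$
\E\tail_\lambda(Y)+\E\|Q_\lambda Y\|_2^2\leq\eta L^\delta.
$$
\end{corollary}

\begin{proof}
With $\lambda_1=CN^\delta$ the tails in the hypothesis of Lemma~\ref{l:recursion} vanish. By~\eqref{e:params}, this proves the conclusion for all $\lambda\geq(\log L)^{\mathbf b_0}$, where $\mathbf b_0$ depends only on $\delta,\kappa$. Applying that statement to blocks of size $N$, we may use Lemma~\ref{l:recursion} again with $\lambda_1=(\log N)^{\mathbf b_0}$. Since $\log N\asymp\log\log L$, we can take $\mathbf b_1=4\mathbf b_0+1$.
\end{proof}

\subsection{Large eigenvalues}\label{s:heavy}

From now on $n$ denotes a large integer.

\begin{lemma}\label{l:heavy}
Let $m$ be sparse with constant $C_0$, and assume that its support is a single $2^n$-cluster. Assume also that $m((\xi-r,\xi+r))\geq C_0^{-1}r^\delta$ for $\xi\in\supp m$ and $1\leq r\leq2^n$. Then there is $c_1>0$, depending only on $\Gamma,C_0$, such that for large $n$ and all $q\in\mathbf I$, the operator $T_m:L^2(m)\to L^2(\mu_q)$ satisfies
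$$
\E\tr(T_mT_m^*-c_1n)_+\geq2^{n\delta}(\log n)^{-\mathbf b_2}.
$$
\end{lemma}

\begin{proof}
1. Put $G=T_m^*T_m$, which has the same nonzero eigenvalues as $T_mT_m^*$. By~\eqref{e:S4},
\begin{equation}\label{e:G}
\tr G\leq C2^{n\delta},\qquad\E\|G\|_2^2\leq Cn2^{n\delta}.
\end{equation}
For integers $n/2\leq i<n$, let $G_i=\mathcal E_{2^{i+1}}(G)-\mathcal E_{2^i}(G)$. By Lemma~\ref{l:mean} and the lower bound on $m$,
\begin{equation}\label{e:G-lower}
\sum_i\E\|G_i\|_2^2\geq c\iint_{|\xi-\xi'|\geq C2^{n/2}}|\xi-\xi'|^{-\delta}\,dm\,dm\geq cn2^{n\delta}.
\end{equation}
The operator $G_i$ consists of the pieces $Y=T_J^*T_{J'}$, where $J\neq J'$ are $2^i$-clusters in the same $2^{i+1}$-cluster. Each $J$ has boundedly many partners $J'$. After a translation, each piece is a block of size $2^i$.

\noindent 2. Put $\lambda=n(\log n)^{\mathbf b_1}$. For each unordered pair $J,J'$, let $Q_\lambda$ and $Q_\lambda'$ be the projections of Lemma~\ref{l:recursion} for $Y$ and $Y^*$. Let $W_{JJ'}$ be obtained from $(1-Q_\lambda)Y(1-Q_\lambda')$ by replacing all singular values above $2\lambda$ by zero, and put $W_{J'J}=W_{JJ'}^*$. Then $Y-W_{JJ'}$ is orthogonal to $W_{JJ'}$ in the Hilbert--Schmidt inner product. By Corollary~\ref{c:block},
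$$
\E\|Y-W_{JJ'}\|_2^2\leq C\eta2^{i\delta}.
$$
Assemble these pieces into self-adjoint operators $W_i$, and put $W=\sum_iW_i$. Fix $\eta$ small enough. Then~\eqref{e:G-lower} gives
\begin{equation}\label{e:W}
\E\tr(GW)=\E\|W\|_2^2\geq cn2^{n\delta}.
\end{equation}

Choose an integer $g=O(\log n)$ with $2^g\geq n^{4/\delta}$. For $L=2^i$, the scale $R$ in~\eqref{e:params} is at least $2^{i-g}$. Since $W_{JJ'}W_{JJ'}^*\leq(1-Q_\lambda)YY^*(1-Q_\lambda)$, we obtain
\begin{equation}\label{e:increments}
\|W_i\|\leq C\lambda,\qquad\|\mathcal E_{2^{i-g}}(W_i^2)\|\leq C\lambda,\qquad\mathcal E_{2^{i-g}}(W_i)=0.
\end{equation}

\noindent 3. Let $V$ be the sum of the $W_{i'}$ with $i'<i$ and $i'\equiv i\pmod{g+1}$. Then $V$ is $2^{i-g}$-diagonal. By~\eqref{e:increments}, $\tr(V^3W_i)=0$ and $\tr(V^2W_i^2)\leq C\lambda\|V\|_2^2$. Expanding and using Cauchy--Schwarz,
\begin{align*}
\tr(V+W_i)^4&\leq\tr V^4+8\tr(V^2W_i^2)+3\tr W_i^4\\
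&\leq\tr V^4+C\lambda\|G\|_2^2+C\lambda^2\|G_i\|_2^2.
\end{align*}
Sum over each residue class using~\eqref{e:G}, and then add the $g+1$ classes by the triangle inequality. This gives
\begin{equation}\label{e:W4}
\E\|W\|_4^4\leq Cg^4\lambda^2n2^{n\delta}.
\end{equation}

\noindent 4. Let $G_+=(G-c_1n)_+$. Then $\|G-G_+\|_2^2\leq c_1n\tr G$. For small $c_1$, \eqref{e:W} therefore implies $\E\tr(G_+W)\geq cn2^{n\delta}$. On the other hand, H\"older's inequality gives
$$
\E\tr(G_+W)\leq(\E\tr G_+)^{\frac12}\,(\E\|G\|_2^2)^{\frac14}\,(\E\|W\|_4^4)^{\frac14}.
$$
By~\eqref{e:G} and~\eqref{e:W4}, $\E\tr G_+\geq c\,2^{n\delta}n/(g^2\lambda)$. So we can take $\mathbf b_2=\mathbf b_1+3$.
\end{proof}

\subsection{Iteration over scales}\label{s:end}

Let $\Xi$ and $T:\ell^2(\Xi)\to L^2(\mu_p)$ be as in Proposition~\ref{p:rank}. There is no longer a parameter $\theta$ in $T$. For $1\leq2^j\leq K$, every $2^j$-cluster $J$ of $\Xi$ has $\#J\asymp2^{j\delta}$. Fix an integer $\ell\geq2+16/\kappa$.

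We first construct a projection of small rank which captures part of every slowly modulated exponential.

\begin{lemma}\label{l:projection}
Let $n$ be large, let $\ell n\leq j\leq\log_2K$, and let $J$ be a $2^j$-cluster of $\Xi$. Put $\rho_*=2^{(\ell-1)n-j}$. Then there are an orthogonal projection $\Omega$ on $L^2(\mu_p)$ and a function $\beta:J\to[0,1]$ such that
$$
\rank\Omega\leq C\frac{\#J}n,\qquad\sum_{\xi\in J}\beta(\xi)\geq c(\log n)^{-\mathbf b_2}\#J.
$$
Moreover, if $\xi\in J$ and $e^{-i\xi x}f(x)$ is constant on each cell of $\mathcal Z_p(\rho_*)$, then
\begin{equation}\label{e:capture}
\|\Omega f\|^2\geq(\beta(\xi)-C2^{-n})\|f\|^2.
\end{equation}
\end{lemma}

\begin{proof}
1. After a modulation we may assume that $0\in J$. Put $\rho=2^{n-j}$, and let $m$ have mass $\rho^\delta$ at each point $\rho\xi$ with $\xi\in J$. Then $m$ satisfies the hypotheses of Lemma~\ref{l:heavy}.

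Write $A(\theta,q)=T_mT_m^*$, acting on $L^2(\mu_q)$. Let $\varphi(y)=(1-c_1n/y)_+$ with $\varphi(0)=0$, and define
$$
F_\xi(\theta,q)=\big\langle\varphi(A(\theta,q))\,e^{i\theta\rho\xi u},\,e^{i\theta\rho\xi u}\big\rangle_{L^2(\mu_q)},\qquad
\beta_0(\xi)=\int\E F_\xi(\cdot,q)\,d\mu(q).
$$
We have $0\leq F_\xi\leq C$ and $\rho^\delta\sum_\xi F_\xi=\tr(A-c_1n)_+$. By Lemma~\ref{l:heavy},
$$
\sum_{\xi\in J}\beta_0(\xi)\geq c(\log n)^{-\mathbf b_2}\#J.
$$

Use $g_q$ to identify $L^2(\mu_q)$ with $L^2(\mu|_{\Lambda\setminus D_b})$ for $q\in D_b$. The exponentials become the vectors $|q-x|^{-\delta}e^{i\theta\rho\xi/(q-x)}$, which are $C2^n$-Lipschitz in $(\theta,q)\in[\frac12,2B]\times\mathbf I$. Hence $A$ is $C4^n$-Lipschitz in the Hilbert--Schmidt norm. The same is true of $\varphi(A)$, because $\varphi$ is $1$-Lipschitz. So $F_\xi$ is $C4^n$-Lipschitz. Extending it and mollifying at scale $8^{-n}$, we approximate it to within $C2^{-n}$ by a smooth function with $C^5$ norm at most $C2^{15n}$.

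\noindent 2. Consider all the cells $I$ of $\mu_p$ with $\theta_I:=r_I/\rho\in[\frac12,2B]$. They have bounded overlap, and there are $O(\rho^{-\delta})$ of them. Let $\Omega_I$ be the spectral projection of $A(\theta_I,q_I)$ onto $(c_1n,\infty)$, transported to $L^2(\mu_p|_I)$ by~\eqref{e:cell}. Its rank is at most $\tr A/(c_1n)\leq C2^{n\delta}/n$, and
$$
\langle\Omega_Ie^{i\xi x},e^{i\xi x}\rangle\geq r_I^\delta F_\xi(\theta_I,q_I).
$$
Let $\Omega$ be the orthogonal projection onto the sum of the ranges of the $\Omega_I$. Then $\rank\Omega\leq C\#J/n$. By bounded overlap, $\sum_I\Omega_I\leq C\Omega$.

\noindent 3. Each of these cells $I$ lies in a unique $I_*\in\mathcal Z_p(\rho_*)$. The subcells of $I_*$ are indexed by $\mathcal W(q_{I_*})$. Apply Lemma~\ref{l:equi} at the point $q_{I_*}$ and the scale $\rho/r_{I_*}\asymp2^{-(\ell-2)n}$. Take for $\Psi$ the product of $\chi(\theta)$ and the smooth approximation to $F_\xi(\theta,q)$, with $\theta=e^{-r}$. Since $\kappa(\ell-2)\geq16$ and $H>0$, we obtain
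$$
\rho^\delta\sum_{I\subset I_*}\chi(\theta_I)F_\xi(\theta_I,q_I)\geq\big(c\beta_0(\xi)-C2^{-n}\big)\,\mu_p(I_*).
$$
Multiply by the constant value of $|f|^2$ on $I_*$ and sum over $I_*$. This gives~\eqref{e:capture} with $\beta=c\beta_0$ for a small enough $c$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:rank}]
1. Say that $\mathsf H(j,\omega,\eta)$ holds if for every $2^j$-cluster $J$ there is an orthogonal projection $P_J$ on $\ell^2(J)$ with
$$
\rank(1-P_J)\leq\omega\,\#J,\qquad\|T_JP_J\|_2^2\leq\eta\,\#J.
$$
Clearly $\mathsf H(0,0,C)$ holds. We claim that for $n,j$ as in Lemma~\ref{l:projection}, $\mathsf H(j-\ell n,\omega,\eta)$ implies
\begin{equation}\label{e:step}
\mathsf H\Big(j,\ \omega+\frac Cn,\ \big(1-c(\log n)^{-\mathbf b_2}\big)\eta+C2^{-n}\Big).
\end{equation}

Fix a $2^j$-cluster $J$, and let $J'$ run over the $2^{j-\ell n}$-clusters inside it. Choose $\xi_{J'}\in J'$ maximizing $\beta$. For $x\in I_*\in\mathcal Z_p(\rho_*)$ and $\xi\in J'$ we have
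$$
e^{i\xi x}=e^{i\xi_{J'}x}\,e^{i(\xi-\xi_{J'})x_{I_*}}+O(2^{-n}).
$$
So, up to a Hilbert--Schmidt error $C2^{-n}(\#J')^{1/2}$, the range of $T_{J'}$ consists of functions to which~\eqref{e:capture} applies with $\xi=\xi_{J'}$. Hence
$$
\|(1-\Omega)T_{J'}P_{J'}\|_2^2\leq\big((1-\beta(\xi_{J'}))\eta+C2^{-n}\big)\#J'.
$$
Put $P=\bigoplus_{J'}P_{J'}$. Since $\sum_{J'}\beta(\xi_{J'})\#J'\geq\sum_{\xi\in J}\beta(\xi)$, summing gives
$$
\|(1-\Omega)T_JP\|_2^2\leq\Big(\big(1-c(\log n)^{-\mathbf b_2}\big)\eta+C2^{-n}\Big)\#J.
$$
Let $P_J$ project onto the intersection of the range of $P$ with the kernel of $\Omega T_J$. Then $T_JP_J=(1-\Omega)T_JPP_J$, and $\rank(1-P_J)\leq\omega\,\#J+\rank\Omega$. This proves~\eqref{e:step}.

\noindent 2. We may assume that $K$ is large. Put
$$
k=\big\lceil(\log\log K)^{\mathbf b_2+3}\big\rceil,\qquad n=\Big\lfloor\frac{\log_2K}{\ell k}\Big\rfloor,
$$
and apply~\eqref{e:step} $k$ times. Let $P$ be the direct sum of the resulting projections over all $2^{k\ell n}$-clusters. Then
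$$
\rank(1-P)\leq C\frac kn\,\#\Xi\leq CK^\delta\frac{k^2}{\log K}
$$
and
$$
\|TP\|_2^2\leq C\big(e^{-ck(\log n)^{-\mathbf b_2}}+k2^{-n}\big)K^\delta\leq CK^\delta e^{-2(\log\log K)^2}.
$$
Thus $T'=T(1-P)$ and $T''=TP$ satisfy~\eqref{e:rank} with $\mathbf b=2\mathbf b_2+6$.
\end{proof}

\end{document}
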